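\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cst}{C$^*$}
\newcommand{\red}{C^*_{\mathrm{red}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Second duals and central sequences]{Second duals and central sequence algebras of reduced \cst-algebras of hyperbolic and free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

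\begin{abstract}
We prove that for every hyperbolic group $G$ the second dual of $\red(G)$ is the direct sum of the group von Neumann algebra and an injective von Neumann algebra. Thus, if $G$ is torsion-free and non-elementary, the regular representation is the only non-injective factor representation of $\red(G)$, up to quasi-equivalence. For free groups we prove a stronger, local statement and use it to determine the ideals, the traces and the Cuntz comparison of the central sequence algebra $F(\red(\F_n))$. This algebra is the unitization of a purely infinite, stably projectionless \cst-algebra whose closed ideals form an explicit chain.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\omega$ be a free ultrafilter on $\N$. For a unital separable \cst-algebra $A$, Kirchberg's invariant $F(A)$ is the relative commutant $A'\cap A_\omega$ in the norm ultrapower \cite{Kir06}. The two extreme types of behavior of this invariant are now understood. Enders and Shulman \cite{ES21} proved that $F(A)$ is commutative exactly when $A$ satisfies Fell's condition. According to the recent solution \cite{OAI26} of a problem of Kirchberg and R\o rdam \cite{KR15}, $F(A)$ has no character exactly when $A$ absorbs the Jiang--Su algebra; see also \cite{PTV26}.

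Between these extremes the basic example is the reduced \cst-algebra of a free group $\F_n$. The factor $L(\F_n)$ has only trivial central sequences, so $F(\red(\F_n))$ has a character. Answering a question from \cite{Kir06}, Ando and Kirchberg \cite{AK16} showed that this algebra is nevertheless non-commutative. In fact it has $M'\cap M^\omega$ as a sub-quotient for every properly infinite injective von Neumann algebra $M$ with separable predual. Their starting point is the following result, for which see \cite[Section 4.1]{AK16}.

\begin{thm}[Glimm, Mar\'echal, Elliott--Woods]\label{thm:GMEW}
Every properly infinite injective von Neumann algebra with separable predual is generated by a representation of any given separable \cst-algebra that is not of type {\rm I}.
\end{thm}

This leaves two questions. Which other von Neumann algebras are generated by $\red(\F_n)$, and what does $F(\red(\F_n))$ look like? Our answer to the first is that there are none, apart from the contribution of the regular representation. It holds for all hyperbolic groups.

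\begin{thm}\label{thm:dual}
Let $G$ be a hyperbolic group or, more generally, a countable weakly amenable group with the Akemann--Ostrand property. Then
\[
\red(G)^{**}=L(G)\oplus P,\qquad P\text{ injective}.
\]
Equivalently, every tempered unitary representation of $G$ that is disjoint from the regular representation generates an injective von Neumann algebra.
\end{thm}

A \cst-algebra is nuclear if and only if its second dual is injective. So the failure of nuclearity of $\red(G)$ is confined to the regular representation. Together with Theorem \ref{thm:GMEW} this gives a complete list.

\begin{cor}\label{cor:list}
Let $G$ be a torsion-free non-elementary hyperbolic group. The von Neumann algebras generated by representations of $\red(G)$ on separable Hilbert spaces are exactly $L(G)$, $M$ and $L(G)\oplus M$, where $M$ runs through the properly infinite injective von Neumann algebras with separable predual. In particular, the simple \cst-algebra $\red(G)$ has exactly one non-injective factor representation up to quasi-equivalence.
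\end{cor}

We turn to the second question. Let $A=\red(\F_n)$, with tracial state $\tau$, and put
\[
J_A=\Big\{(x_m)_m\in A_\omega:\ \lim_{m\to\omega}\tau(x_m^*x_m)=0\Big\},\qquad J_F=J_A\cap F(A).
\]
For sequences $\alpha,\beta$ in $(0,\infty)$ that are bounded above, write $\alpha\le\beta$ if $\lim_{m\to\omega}\alpha_m/\beta_m<\infty$. Identifying $\alpha$ and $\beta$ when $\alpha\le\beta\le\alpha$, we obtain a totally ordered set $\Gamma$ of \emph{rates of decay}. Its largest element is the constant sequence $1$.

\begin{thm}\label{thm:main}
Let $A=\red(\F_n)$, where $2\le n\le\infty$.
\begin{itemize}
\item[(i)] $F(A)=\C1+J_F$, and $J_F$ contains every proper closed ideal of $F(A)$. The character with kernel $J_F$ is the only tracial state of $F(A)$.
\item[(ii)] $J_F$ is purely infinite and stably projectionless. If $e\in J_F$ and $f\in F(A)$ are positive, then $e\precsim f$ in $F(A)$ if and only if $e\precsim f$ in $A_\omega$.
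\item[(iii)] The set of proper closed ideals of $F(A)$ is order isomorphic to the set of initial segments of $\Gamma$ that have no largest element, the empty segment included. In particular it is totally ordered and does not depend on $n$.
\item[(iv)] $A$ has property {\rm(SI)} of Matui and Sato, although it is not nuclear.
\end{itemize}
\end{thm}

By (i), the only non-zero von Neumann algebra that is a quotient of $F(A)$ is $\C$. Hence the sub-quotients in \cite{AK16} cannot be replaced by quotients. We derive Theorem \ref{thm:main} from a local strengthening of Theorem \ref{thm:dual}.

\begin{thm}\label{thm:nuc}
Let $A=\red(\F_n)$, where $2\le n\le\infty$. For every $c\in J_A$, the map $A\ni a\mapsto c^*ac\in A_\omega$ is nuclear.
\end{thm}

The proof of Theorem \ref{thm:dual} combines the work of Haagerup and Pisier on tensors of the form $\sum x_i\otimes\bar x_i$ with the Akemann--Ostrand property and local reflexivity. The last two are also the ingredients of Ozawa's solidity theorem \cite{Oz04}, which is the closest earlier result known to us. That theorem produces injective subalgebras of $L(G)$, whereas ours concerns all the other representations. The proof of Theorem \ref{thm:nuc} plays concentration of measure against strong convergence of random matrices, a strategy due to Hayes \cite{Hay22}. The passage from nuclear maps to central sequences adapts the excision method of Kirchberg \cite{Kir06} and of Matui and Sato \cite{MS12}, see also \cite{KR14}, to elements of vanishing trace.

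\begin{rem}
Some hypothesis like the Akemann--Ostrand property is needed in Theorem \ref{thm:dual}. The group $\F_2\times\mathbb Z$ is weakly amenable, and its quotient map onto $\F_2$ gives a tempered representation that generates $L(\F_2)$ and is disjoint from the regular one. We do not know whether Theorems \ref{thm:main} and \ref{thm:nuc} extend to all torsion-free non-elementary hyperbolic groups.
\end{rem}

\section{Preliminaries and notations}

\subsection{The reduced free group \cst-algebra}\label{sec:free}
Let $A=\red(\F_n)\subset N=L(\F_n)$. We write $\lambda$ for the regular representation, $g_1,g_2,\dots$ for the generators and $|g|$ for the word length. The symbol $\tau$ also denotes $\Tr\otimes\tau$ on $M_k(N)$, and $d_\tau(x)$ is the trace of the support projection of $x\ge0$. The algebra $A$ is simple and exact, and $\tau$ is its only tracial state. We use three further facts.

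First, $A$ has \emph{strict comparison}: if $x,y$ are positive matrices over $A$ and $d_\tau(x)<d_\tau(y)$, then $x\precsim y$. See \cite{AGKP25}, and \cite[Proposition 6.3.2]{Ro12} for $n=\infty$.

Second, by the inequality of Murray and von Neumann there is a constant $C$ such that
\begin{equation}\label{eq:gap}
\|x-(\id\otimes\tau)(x)\otimes1\|_2\le C\sum_{i=1,2}\|[x,1\otimes\lambda(g_i)]\|_2,\qquad x\in M_k(N).
\end{equation}
In particular $\chi((x_m)_m)=\lim_\omega\tau(x_m)$ is a character of $F(A)$, with kernel $J_F$.

Third, let $n<\infty$ and $t>0$. Haagerup \cite{Ha79} proved that $\lambda(g)\mapsto e^{-t|g|}\lambda(g)$ defines a unital completely positive (u.c.p.) map $\mu_t\colon N\to A$, and that $\|\mu_t(x)\|\le C_t\|x\|_2$. Hence $\varphi\circ\mu_t$ is a normal state on $N$ for every state $\varphi$ on $A$. As $t\to0$, $\mu_t(x)\to x$ in norm for $x\in A$, and in $\|\cdot\|_2$ for $x\in N$.

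\subsection{Ranks in the ultrapower}
For a positive $x\in M_k(A_\omega)$, choose a positive lift $(x_m)_m$ and put
\[
\rho_x(t)=\big(d_\tau((x_m-t)_+)\big)_m,\qquad t>0.
\]
Inequalities between such sequences are required for $\omega$-almost all $m$. Recall that $\|a-b\|<t$ implies $(a-t)_+\precsim b$ for positive $a,b$. So if $\rho'_x$ comes from another lift, then $\rho'_x(t')\le\rho_x(t)$ for $t<t'$. We have $x\in M_k(J_A)$ if and only if $\lim_\omega\rho_x(t)=0$ for all $t>0$.

We write $x\lhd y$ if for every $t>0$ there are $K,t'>0$ with $\rho_x(t)\le K\rho_y(t')$. This relation is transitive and independent of the lifts. It holds whenever $x$ lies in the closed ideal of $A_\omega\otimes\cK$ generated by $y$.

We also use the $\ep$-test \cite[Lemma A.1]{Kir06}, \cite[Lemma 3.1]{KR14}. It says that countably many norm conditions on an element of an ultraproduct of sets can be met exactly, provided that any finitely many of them can be met approximately.

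\subsection{Nuclear maps and excision}
A completely positive map $\theta\colon A\to B$ is nuclear if and only if, for every \cst-algebra $Q$, the map $\theta\otimes\id$ is bounded from $A\otimes_{\min}Q$ to $B\otimes_{\max}Q$; see \cite[Corollary 3.8.8]{BO08}. The following standard lemma is the basis of the method of \cite{Kir06,MS12}.

\begin{lemma}\label{lem:excision}
Let $A$ be unital, separable, simple and infinite-dimensional, let $\psi\colon A\to M_l$ be completely positive, let $\cF\subset A$ be finite and let $\eta>0$. There are $d_1,\dots,d_l\in A$ and non-zero positive contractions $h,h_0\in A$ such that $hh_0=h_0$ and
\[
\|hd_i^*ad_jh-\psi(a)_{ij}h^2\|<\eta,\qquad a\in\cF,\quad 1\le i,j\le l.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a pure state. The image of its GNS representation contains no non-zero compact operator. By Glimm's lemma \cite[Section 1.7]{BO08} there are $d_j\in A$ such that $\varphi(d_i^*ad_j)$ is as close to $\psi(a)_{ij}$ as we wish, for $a\in\cF$. Excision of $\varphi$ \cite{AAP86} gives a positive $h$ of norm one satisfying the inequalities. For small $\kappa>0$, put $h_0=(h-1+\kappa)_+$ and replace $h$ by $\min(1,h/(1-\kappa))$.
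\end{proof}

\section{The second dual}

Let $D$ be a \cst-algebra and $\bar D$ its complex conjugate. For $x=(x_1,\dots,x_l)\in D^l$ put
\[
|x|_{\max}=\Big\|\sum_i x_i\otimes\bar x_i\Big\|_{D\otimes_{\max}\bar D}^{1/2},\qquad
|x|_{\min}=\Big\|\sum_i x_i\otimes\bar x_i\Big\|_{D\otimes_{\min}\bar D}^{1/2}.
\]
If $N$ is a von Neumann algebra with a faithful normal tracial state and $x\in N$, let $x^\circ$ be the operator $\xi\mapsto\xi x^*$ on $L^2(N)$. The next theorem is proved in \cite[Chapters 22 and 23]{Pi20}; see also \cite{Pi95}.

\begin{thm}[Haagerup, Pisier]\label{thm:HP}
Let $D$ be a \cst-algebra.
\begin{itemize}
\item[(a)] The norm $|\cdot|_{\max}$ is obtained by complex interpolation, with parameter $1/2$, between the norms $\|\sum x_ix_i^*\|^{1/2}$ and $\|\sum x_i^*x_i\|^{1/2}$ on $D^l$.
\item[(b)] If $D=N$ is a tracial von Neumann algebra, then $|x|_{\max}^2=\|\sum x_ix_i^\circ\|_{\cL(L^2(N))}$.
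\item[(c)] $D$ has the weak expectation property if and only if $|x|_{\max}=|x|_{\min}$ for all $l$ and all $x\in D^l$.
\end{itemize}
\end{thm}

We note three consequences. By (a), every completely bounded map $u$ between \cst-algebras satisfies
\begin{equation}\label{eq:cb}
|u(x)|_{\max}\le\|u\|_{\mathrm{cb}}\,|x|_{\max}.
\end{equation}
If $D$ is a von Neumann algebra, the row and column norms are equivalent dual norms. By the duality theorem for interpolation, so is $|\cdot|_{\max}$, and therefore it is weak$^*$ lower semicontinuous. Finally, in (c) it suffices to have $|x|_{\max}\le\Lambda|x|_{\min}$ for a constant $\Lambda$. Indeed, if $t=\sum x_i\otimes\bar x_i$, then $(t^*t)^k$ is again a tensor of this form, and we may take $2k$-th roots.

\begin{prop}\label{prop:dual}
Let $N$ be a von Neumann algebra with a faithful normal tracial state, and let $A\subset N$ be a weakly dense, unital, locally reflexive \cst-subalgebra. Assume the following.
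\begin{itemize}
\item[(1)] There are $\Lambda<\infty$ and a net of maps $u_\alpha\colon N\to A$ with $\|u_\alpha\|_{\mathrm{cb}}\le\Lambda$ and $\|u_\alpha(a)-a\|\to0$ for all $a\in A$.
\item[(2)] The map $a\otimes\bar b\mapsto ab^\circ+\cK$ from $A\odot\bar A$ to $\cL(L^2(N))/\cK$ is continuous for the minimal norm.
\end{itemize}
Then $A^{**}=N\oplus P$ with $P$ injective.
\end{prop}

\begin{proof}
The kernel of the normal surjection $A^{**}\to N$ is $P=zA^{**}$ for a central projection $z$. Let $\pi(a)=za$ for $a\in A$. By (1) and \eqref{eq:cb}, the norm $|b|_{\max}$ of $b\in A^l$ computed in $A$ is at most $\Lambda$ times the same norm computed in $N$. With Theorem \ref{thm:HP}(b) we obtain
\begin{equation}\label{eq:compare}
|\pi(b)|_{\max}^2\le\Lambda^2\Big\|\sum_i b_ib_i^\circ\Big\|,\qquad b\in A^l,
\end{equation}
where the left side is computed in $P$.

By Kaplansky's theorem there is a net of positive contractions $c\in A$ that converges strongly to $z$ in $A^{**}$. Thus $c\to0$ strongly in $N$ and $\pi(c)\to1$ strongly in $P$. Fix $b\in A^l$ and put $T=\sum b_ib_i^\circ$. Applying \eqref{eq:compare} to the tuple $(cb_ic)_i$ gives
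\[
|(\pi(cb_ic))_i|_{\max}^2\le\Lambda^2\|cc^\circ\,T\,cc^\circ\|.
\]
The self-adjoint contractions $cc^\circ$ tend strongly to $0$, so $\|cc^\circ Kcc^\circ\|\to0$ for every compact $K$. Hence $\limsup\|cc^\circ Tcc^\circ\|$ is at most the essential norm of $T$, which is at most $|b|_{\min}^2$ by (2). Lower semicontinuity now yields
\begin{equation}\label{eq:key}
|\pi(b)|_{\max}\le\Lambda|b|_{\min},\qquad b\in A^l.
\end{equation}

Let $x\in P^l$, and let $E\subset A^{**}$ be a finite-dimensional operator system containing the $x_i$. Local reflexivity provides a net of complete contractions $\phi\colon E\to A$ that converges to the inclusion in the point-weak$^*$ topology. We have $|\phi(x)|_{\min}\le|x|_{\min}$ and $\pi(\phi(x_i))\to x_i$ weak$^*$. By \eqref{eq:key} and lower semicontinuity, $|x|_{\max}\le\Lambda|x|_{\min}$. So $P$ has the weak expectation property. A von Neumann algebra with this property is injective.
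\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Take $A=\red(G)$ and $N=L(G)$. Weak amenability gives (1), by means of finitely supported multipliers. It also implies that $A$ is exact, hence locally reflexive \cite[Chapters 9 and 12]{BO08}. Condition (2) is the Akemann--Ostrand property. Hyperbolic groups are weakly amenable \cite{Oz08} and have this property; see \cite{AO75} for free groups, and \cite{Oz04}, \cite[Chapter 15]{BO08} in general. A representation of $A$ disjoint from the regular one generates a direct summand of $P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
The algebra $\red(G)$ is simple and has a unique tracial state \cite{dlH88}, and $L(G)$ is a non-injective II$_1$ factor. A finite summand of $P$ would give a second tracial state, so $P$ is properly infinite. Hence only the listed algebras occur. Each $M$ occurs by Theorem \ref{thm:GMEW}. The corresponding representation is disjoint from the regular one, so $L(G)\oplus M$ occurs as well.
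\end{proof}

\section{Compressions to small corners}

In this section $A=\red(\F_n)$ and $N=L(\F_n)$, with $n<\infty$ until the last proof. We fix a finite non-empty set $S\subset\F_n$. For a \cst-algebra $Q$, let
\[
\cB(Q)=\Big\{q=(q_g)_{g\in S}\in Q^S:\ \Big\|\sum_{g\in S}\lambda(g)\otimes q_g^{\op}\Big\|_{A\otimes_{\min}Q^{\op}}\le1\Big\}.
\]
This is the unit ball of a norm on $Q^S$ that dominates $\max_g\|q_g\|$. Completely positive contractions $Q\to Q'$ map $\cB(Q)$ into $\cB(Q')$. For matrices we identify $q^{\op}$ with the transpose $q^{\mathrm t}$.

\subsection{Random matrices}
Let $U=(U_1,\dots,U_n)$ be Haar distributed in $U(k)^n$, and let $g\mapsto U_g$ be the resulting representation of $\F_n$. We use the following three theorems.
\begin{itemize}
\item[(R1)] Almost surely, $\mathrm{tr}(U_g)\to\tau(\lambda(g))$ for all $g$, and $\|\sum a_gU_g\|\to\|\sum a_g\lambda(g)\|$ for all $\sum a_gg\in\C\F_n$, as $k\to\infty$ \cite{CM14}.
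\item[(R2)] For every $\eta>0$, the probability that $\|\sum_{g\in S}U_g\otimes q_g^{\mathrm t}\|>1+\eta$ tends to $0$ as $k\to\infty$, uniformly in $r\le k$ and $q\in\cB(M_r)$. See \cite{BC23} or \cite{CGV24}, where much larger $r$ are allowed.
\item[(R3)] There is an absolute constant $c_0>0$ such that every function $f$ on $U(k)^n$ that is $L$-Lipschitz for the Hilbert--Schmidt metric satisfies $\mathbb P(f\ge\mathbb Ef+s)\le\exp(-c_0ks^2/L^2)$ \cite[Corollary 17]{MM13}.
\end{itemize}

\begin{lemma}\label{lem:matrix}
For every $\delta>0$ there is $\ep>0$ with the following property. Let $0<\alpha\le\ep$ and $r=\lfloor\alpha k\rfloor$. Almost surely, for all large $k$,
\[
\re\sum_{g\in S}\Tr(V^*U_gVq_g)\le\Tr(V^*V)+\delta r
\]
for all contractions $V\in M_{k,r}$ and all $q\in\cB(M_r)$.
\end{lemma}

\begin{proof}
For $q\in\cB(M_r)$ put
\[
f_q(U)=\frac1r\sup_{\|V\|\le1}\Big(\re\sum_{g\in S}\Tr(V^*U_gVq_g)-\Tr(V^*V)\Big).
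\]
On Hilbert--Schmidt matrices, $V\mapsto\sum U_gVq_g$ is the operator $\sum U_g\otimes q_g^{\mathrm t}$. Since $\Tr(V^*V)\le r$, we get
\[
0\le f_q(U)\le\Big(\Big\|\sum_g U_g\otimes q_g^{\mathrm t}\Big\|-1\Big)_+\le|S|.
\]
By (R2), $\mathbb Ef_q\le\delta/4$ for all $q$ once $k$ is large.

The Hilbert--Schmidt norm of $Vq_gV^*$ is at most $\sqrt r$. Hence $f_q$ is Lipschitz with constant $r^{-1/2}\sum_{g\in S}|g|$. By (R3), for large $k$,
\[
\mathbb P(f_q>\delta/2)\le\exp(-c_1kr),
\]
where $c_1>0$ depends only on $S$ and $\delta$.

Moreover $|f_q-f_{q'}|\le|S|\max_g\|q_g-q_g'\|$. The set $\cB(M_r)$ is the unit ball of a normed space of real dimension $2|S|r^2$. So it contains a $\delta/(2|S|)$-net with at most $\exp(c_2r^2)$ elements, where $c_2>0$ depends only on $S$ and $\delta$. Therefore
\[
\mathbb P\Big(\sup_qf_q>\delta\Big)\le\exp(c_2r^2-c_1kr).
\]
For $\ep=\min(1,c_1/(2c_2))$ this is summable in $k$, and the Borel--Cantelli lemma applies.
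\end{proof}

\subsection{Vectors of small support}
For $q\in\cB(N)$ and $\xi,\zeta\in L^2(N)$, put
\[
B_q(\xi,\zeta)=\sum_{g\in S}\langle\lambda(g)\xi q_g,\zeta\rangle.
\]

\begin{lemma}\label{lem:flat}
Let $\delta$ and $\ep$ be as in Lemma \ref{lem:matrix}. If $p\in N$ is a projection with $\tau(p)\le\ep$, $\xi\in Np$ and $q\in\cB(N)$, then
\[
\re B_q(\xi,\xi)\le\|\xi\|_2^2+\delta\,\|\xi\|^2\,\tau(p).
\]
\end{lemma}

\begin{proof}
We may assume that $\|\xi\|=1$ and $\alpha=\tau(p)>0$. The left side is $\|\cdot\|_2$-continuous in $q$. Replacing $q$ by $\mu_t(q)$, scaling and approximating in norm, we may assume that $q_g\in\C\F_n$ and $\|\sum\lambda(g)\otimes q_g^{\op}\|_{\min}<1$.

Choose a sequence $U^{(k)}$ that satisfies (R1) and the conclusion of Lemma \ref{lem:matrix} for this $\alpha$. It defines a $*$-homomorphism $A\to\prod M_k/\bigoplus M_k$. Since $A$ is exact,
\[
\limsup_k\Big\|\sum_g\lambda(g)\otimes q_g(U^{(k)})^{\mathrm t}\Big\|_{\min}\le\Big\|\sum_g\lambda(g)\otimes q_g^{\op}\Big\|_{\min}<1.
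\]
The sequence also defines a trace-preserving embedding of $N$ into the tracial ultraproduct of the $M_k$. Lift $p$ to projections $p_k$ of rank $\lfloor\alpha k\rfloor$, and $\xi$ to contractions $V_k\in M_kp_k$. For large $k$, the tuple $(p_kq_g(U^{(k)})p_k)_g$ lies in $\cB(p_kM_kp_k)$. Apply Lemma \ref{lem:matrix} to this tuple and $V_k$, divide by $k$, and take the limit along the ultrafilter.
\end{proof}

The next step removes the operator norm of $\xi$ from the estimate.

\begin{lemma}\label{lem:support}
For every $\delta>0$ there is $\ep>0$ such that $|B_q(\xi,\xi)|\le(1+\delta)\|\xi\|_2^2$ for all $q\in\cB(N)$ and all $\xi\in L^2(N)$ whose right support has trace at most $\ep$.
\end{lemma}

\begin{proof}
Multiplying $q$ by a scalar, it suffices to bound the real part. Let $\|\xi\|_2=1$. Choose $L\in\N$ with $34|S|/L\le\delta/2$, put $\delta'=2^{-L-2}\delta$, and let $\ep$ be given by Lemma \ref{lem:flat} for $\delta'$.

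Since $N$ is diffuse, we can write $|\xi|=\int_0^1\sigma(s)\,dP(s)$. Here $P(s)$ is an increasing family of projections with $\tau(P(s))=s$, and $\sigma$ is non-increasing and vanishes for $s>\ep$. For $j\ge0$ put
\[
e_j=P(2^{-j}\ep)-P(2^{-j-1}\ep),\qquad h_j=\sigma(2^{-j-1}\ep),\qquad a_j=h_j\tau(e_j)^{1/2}.
\]
Then $\xi=\sum\xi e_j$ and $\|\xi e_j\|\le h_j$. Also $a_j^2\le2\|\xi e_{j+1}\|_2^2$, so $\sum a_j^2\le2$. The operator $(\xi e_i)^*\lambda(g)\xi e_jq_g$ has norm at most $h_ih_j$, and its support has trace at most $\min(\tau(e_i),\tau(e_j))$. Hence
\begin{equation}\label{eq:cross}
|B_q(\xi e_j,\xi e_i)|\le|S|\,a_ia_j\,2^{-|i-j|/2}.
\end{equation}

There are $L$ ways to cut $\mathbb Z$ into consecutive intervals of length $L$. At most $|i-j|$ of them separate $i$ from $j$. Since $\sum_{d\in\mathbb Z}|d|2^{-|d|/2}<17$, for one of these ways the sum of the right side of \eqref{eq:cross} over all separated pairs is at most $34|S|/L$.

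For each interval $I$ of this partition that meets $\{0,1,\dots\}$, let $p_I=\sum_{j\in I,\,j\ge0}e_j$. Then $\|\xi p_I\|^2\tau(p_I)\le2^La_{\max I}^2$. By Lemma \ref{lem:flat},
\[
\re B_q(\xi,\xi)\le\frac\delta2+\sum_I\Big(\|\xi p_I\|_2^2+\delta'2^La_{\max I}^2\Big)\le1+\delta.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:small}
For every $\delta>0$ there is $\ep>0$ with the following property. Let $c\in A$ be a positive contraction with $\tau(c)<\ep$, let $Q$ be a unital \cst-algebra, and let $y=\sum_{g\in S}\lambda(g)\otimes y_g\in A\odot Q$ satisfy $\|y\|_{\min}\le1$. Then
\[
|\Omega((c\otimes1)y(c\otimes1))|\le1+\delta
\]
for every state $\Omega$ on $A\otimes_{\max}Q$.
\end{prop}

\begin{proof}
Let $\ep_0$ be given by Lemma \ref{lem:support} for $\delta/2$. Put $\kappa=\delta/(4|S|)$ and $\ep=\kappa\ep_0$. As $t\to0$, the states $\Omega\circ(\mu_t\otimes\id)$ converge weak$^*$ to $\Omega$. So we may assume that the restriction of $\Omega$ to $A$ extends to a normal state on $N$, given by a unit vector $\xi\in L^2(N)$.

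In the GNS representation of $\Omega$, the cyclic subspace for $A$ is then isomorphic to $\overline{N\xi}=L^2(N)p$, where $p$ is the right support of $\xi$. The compression of $Q$ to this subspace commutes with $A$. Hence it is given by a u.c.p.\ map $Q\to(pNp)^{\op}$. Let $q_g^{\op}$ be the image of $y_g$. Then $q\in\cB(N)$ and
\[
\Omega((c\otimes1)y(c\otimes1))=B_q(c\xi,c\xi).
\]
Put $c'=c\,1_{[\kappa,1]}(c)$. The left support of $c'\xi$ has trace at most $\tau(c)/\kappa<\ep_0$, and so does its right support. Since $\|c-c'\|\le\kappa$, we get
\[
|B_q(c\xi,c\xi)|\le|B_q(c'\xi,c'\xi)|+2|S|\kappa\le1+\delta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:nuc}}
Assume first that $n<\infty$. Using an approximate unit of $J_A$, we may assume that $c$ is a positive contraction. Lift it to positive contractions $c_m$, so that $\lim_\omega\tau(c_m)=0$, and let $\theta(a)=cac$.

Let $Q=C^*(\F_\infty)$, and let $y\in\C\F_n\odot Q$ be self-adjoint. By Proposition \ref{prop:small},
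\[
\lim_{m\to\omega}\|(c_m\otimes1)y(c_m\otimes1)\|_{A\otimes_{\max}Q}\le\|y\|_{\min}.
\]
Because $Q$ has the lifting property, the natural map
\[
\ell_\infty(X,A)\otimes_{\max}Q\to\ell_\infty(X,A\otimes_{\max}Q)
\]
is isometric for every set $X$ \cite{Pi22}. For $X\in\omega$, the algebra $A_\omega$ is a quotient of $\ell_\infty(X,A)$. Thus $\|(\theta\otimes\id)(y)\|_{\max}\le\|y\|_{\min}$. It follows that $\theta\otimes\id$ is bounded from $A\otimes_{\min}Q$ to $A_\omega\otimes_{\max}Q$.

Every unital separable \cst-algebra is a quotient $Q/I$. Since $A$ is exact, the map just obtained descends to $A\otimes_{\min}(Q/I)\to A_\omega\otimes_{\max}(Q/I)$. It is completely positive, hence contractive. This proves the criterion for nuclearity for all unital separable algebras. The general case follows by passing to unitizations and separable subalgebras. So $\theta$ is nuclear.

For $n=\infty$, embed $\F_\infty$ in $\F_2$. Apply the above in $\red(\F_2)_\omega$, and compose with the ultrapower of the conditional expectation onto $\red(\F_\infty)$.\qed

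\section{Proof of the structure theorem for $F(A)$}

Throughout this section $A=\red(\F_n)$ with $2\le n\le\infty$. Elements of $A$ act diagonally on matrices over $A_\omega$, so that $M_k(F(A))=M_k(A_\omega)\cap A'$.

\subsection{Comparison of central sequences}
Non-amenability forces the spectral projections of an element of $J_F$ to have very different sizes.

\begin{lemma}\label{lem:growth}
Let $e\in M_k(J_F)$ be positive and let $0<t<t'$. Then $\rho_e(t')\le\eta\,\rho_e(t)$ for every $\eta>0$.
\end{lemma}

\begin{proof}
Put $x_m=(e_m-t)_+$ and $r_m=d_\tau(x_m)$, so that $\lim_\omega r_m=0$. We have
\[
\|(\id\otimes\tau)(x_m)\otimes1\|_2\le\tau(x_m)\le r_m^{1/2}\|x_m\|_2.
\]
The support of $[x_m,\lambda(g_i)]$ has trace at most $2r_m$, so
\[
\|[x_m,\lambda(g_i)]\|_2\le(2r_m)^{1/2}\|[x_m,\lambda(g_i)]\|.
\]
The last operator norm tends to $0$ along $\omega$. By \eqref{eq:gap}, $\|x_m\|_2^2=o(r_m)$ along $\omega$. Finally, $\|x_m\|_2^2\ge(t'-t)^2d_\tau((e_m-t')_+)$.
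\end{proof}

\begin{lemma}\label{lem:outer}
Let $e\in M_k(J_F)$ and $y\in A_\omega$ be positive, with $e\lhd y$. Then $e\precsim y$ in $M_k(A_\omega)$.
\end{lemma}

\begin{proof}
Fix $t>0$, and choose $K,t'>0$ with $\rho_e(t/2)\le K\rho_y(t')$. By Lemma \ref{lem:growth}, for $\omega$-almost all $m$, either $(e_m-t)_+=0$ or $d_\tau((e_m-t)_+)<d_\tau((y_m-t')_+)$. Strict comparison gives $v_m\in M_{1,k}(A)$ such that $v_m^*v_m=(e_m-2t)_+$ and $v_mv_m^*$ lies in the hereditary subalgebra generated by $(y_m-t')_+$. Let $\phi(s)=\min(1,s/t')$. The bounded sequence $v=(v_m)_m$ satisfies $\phi(y)v=v$ and $v^*v=(e-2t)_+$. Thus $(e-2t)_+\precsim y$ for every $t>0$.
\end{proof}

Theorem \ref{thm:nuc} allows us to make this comparison central.

\begin{prop}\label{prop:central}
Let $e\in M_k(J_F)$ and $f\in F(A)$ be positive, with $e\lhd f$. For every $t>0$ there is $s\in M_{1,k}(F(A))$ with $s^*s=(e-t)_+$ and $ss^*\in\overline{fF(A)f}$. In particular, $e\precsim f$ in $M_k(F(A))$.
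\end{prop}

\begin{proof}
Put $e_0=(e-t)_+$ and $e_1=(e-t/2)_+$. Choose $K,t'>0$ with $\rho_e(t/2)\le K\rho_f(2t')$. Put $f_0=(f-t')_+$ and $f_1=\min(1,f/t')$. Then $e_1\lhd f_0$ and $f_1f_0=f_0$.

It suffices to find $s\in M_{1,k}(A_\omega)$ such that
\begin{equation}\label{eq:goal}
f_1s=s,\qquad s^*as=e_0a\quad(a\in A).
\end{equation}
Indeed, expanding $(as-sa)^*(as-sa)$ and using \eqref{eq:goal} gives $0$, so $s$ has entries in $F(A)$. By the $\ep$-test, it is enough to obtain $f_1s=s$ together with the second equation up to a given error, for $a$ in a given finite set $\cF\ni1$.

The map $\theta(a)=e_0^{1/2}ae_0^{1/2}=e_0a$ from $A$ to $M_k(A_\omega)$ is nuclear. To see this, approximate it by $e_0^{1/2}(cac)e_0^{1/2}$, with $c$ in an approximate unit of $J_A$, and apply Theorem \ref{thm:nuc}. So on $\cF$ we may approximate $\theta$ by $\gamma\circ\psi$, where $\psi\colon A\to M_l$ and $\gamma\colon M_l\to M_k(A_\omega)$ are completely positive. Compressing by a contraction in $C^*(e_1)$ that acts as a unit on $e_0$, we may assume that $\gamma$ takes values in the hereditary subalgebra generated by $e_1$.

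Write $\gamma(e_{ij})=c_i^*c_j$ with $c_j\in M_{lk,k}(A_\omega)$, and put $w=\sum_jc_jc_j^*$. Then $w\precsim e_1^{\oplus l}$. Take $d_j,h,h_0$ from Lemma \ref{lem:excision} for $\psi$ and $\cF$, with $\eta(\sum\|c_j\|)^2$ small.

Put $y=h_0f_0$. This element is positive because $f_0$ commutes with $A$. Since $A$ is simple, $1=\sum b_i^*h_0b_i$ for finitely many $b_i\in A$, and then $f_0=\sum b_i^*yb_i$. Hence $e_1^{\oplus l}\lhd f_0\lhd y$, and Lemma \ref{lem:outer} gives $w\precsim y$.

Thus for every continuous $\phi\colon[0,\infty)\to[0,1]$ vanishing near $0$ there is $v\in M_{1,lk}(A_\omega)$ with $v^*v=\phi(w)$ and $vv^*\in\overline{yA_\omega y}$. Choose $\phi$ so that $v^*vc_j$ is very close to $c_j$ for all $j$. Note that $hv=v=f_1v$.

Set $s=\sum_jd_jvc_j$. Since $f_1$ commutes with the $d_j$, we have $f_1s=s$. For $a\in\cF$,
\[
s^*as=\sum_{i,j}c_i^*v^*hd_i^*ad_jhvc_j\approx\sum_{i,j}\psi(a)_{ij}\,c_i^*v^*vc_j\approx\gamma(\psi(a))\approx e_0a,
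\]
and each error can be made arbitrarily small.
\end{proof}

\subsection{Central sequences of prescribed size}

\begin{prop}\label{prop:exist}
Let $\alpha,\beta$ be bounded sequences in $(0,\infty)$ with $\lim_\omega\alpha_m/\beta_m=0$. There is a positive $e\in F(A)$, with a positive lift, such that $\rho_e(1/2)\ge\alpha$ and $\rho_e(t)\le\beta$ for all $t>0$.
\end{prop}

\begin{proof}
Let $X_m$ be the set of $s\in A$ with
\[
\|s\|\le2,\qquad d_\tau(s^*s)\le\beta_m,\qquad d_\tau((s^*s-\tfrac12)_+)\ge\alpha_m.
\]
We shall find $s=(s_m)_m$, with $s_m\in X_m$ for $\omega$-almost all $m$, such that $\phi(a)=s^*as$ satisfies
\begin{equation}\label{eq:oz}
\phi(a)\phi(b)=\phi(1)\phi(ab),\qquad a,b\in A.
\end{equation}
Granting this, put $e=ss^*$. By \eqref{eq:oz}, $\phi(1)$ commutes with $\phi(A)$. Each of the four terms in the expansion of $([e,a]s)^*([e,a]s)$ equals $\pm\phi(1)^2\phi(a^*a)$, and they cancel. So $[e,a]e=0$ for all $a\in A$, and taking adjoints gives $e[e,a]=0$. Hence $e^2$, and with it $e$, commutes with $A$. The rank conditions hold by the definition of $X_m$.

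By the $\ep$-test it suffices to obtain \eqref{eq:oz} approximately on a finite set. The cone $C_0((0,1])\otimes A$ is quasidiagonal \cite{Vo91}. So there is a completely positive contraction $\psi\colon A\to M_l$ with $\|\psi(1)\|>9/10$ that satisfies \eqref{eq:oz} approximately on this set. Take $d_j,h,h_0$ from Lemma \ref{lem:excision}, for a finite set containing $1$ and the relevant products, and with $l^2\eta$ small.

We have $\lim_\omega\alpha_m=0$, and $\lambda(g_1)$ is a Haar unitary. Apply strict comparison to a suitable function of $\lambda(g_1)$, first against $h_0$ and then, for $l$ copies, against $1$. For $\omega$-almost all $m$ we obtain a positive contraction $x\in\overline{h_0Ah_0}$ and elements $v_1,\dots,v_l\in A$ with
\[
v_iv_j^*=\delta_{ij}x,\qquad d_\tau(x)\le2\alpha_m,\qquad d_\tau((x-\tfrac9{10})_+)\ge\alpha_m.
\]
The map $\gamma\colon M_l\to A$ given by $\gamma(e_{ij})=v_i^*v_j$ is a completely positive contraction that satisfies \eqref{eq:oz} exactly.

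Put $s_m=\sum d_jv_j$. Since $hv_j=v_j$, we have $\|s_m^*as_m-\gamma(\psi(a))\|\le l^2\eta$ for the relevant $a$. This gives \eqref{eq:oz} approximately. Moreover $d_\tau(s_m^*s_m)\le2l\alpha_m\le\beta_m$ for $\omega$-almost all $m$. The element $\gamma(\psi(1))$ is Murray--von Neumann equivalent to $\psi(1)\otimes x$, so $d_\tau((\gamma(\psi(1))-\frac45)_+)\ge\alpha_m$. Hence $s_m\in X_m$ when $l^2\eta<3/10$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
(ii) If $e\precsim f$ in $A_\omega$, then $e\lhd f$, so $e\precsim f$ in $F(A)$ by Proposition \ref{prop:central}. The converse is clear. For positive $e\in J_F$ we have $e\oplus e\lhd e$, hence $e\oplus e\precsim e$. This means that $J_F$ is purely infinite \cite[Theorem 4.16]{KR00}. A projection $p\in M_k(J_F)$ lifts to a sequence of projections, so $\rho_p(1/4)=\rho_p(1/2)$. Lemma \ref{lem:growth} then forces $p=0$.

\smallskip
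(i) We saw in Section \ref{sec:free} that $J_F=\ker\chi$. Let $f\in F(A)$ be positive with $\chi(f)>0$. Then $f-\chi(f)1\in J_A$, so $\lim_\omega\rho_f(\chi(f)/2)=1$. Thus $e\lhd f$, and hence $e\precsim f$, for every positive $e\in J_F$. The closed ideal generated by $f$ therefore contains $J_F$ properly, and equals $F(A)$. So every proper closed ideal lies in $J_F$. If $\sigma$ is a tracial state and $e\in J_F$ is positive, then $2d_\sigma(e)\le d_\sigma(e)\le1$ by (ii). Hence $\sigma(J_F)=0$ and $\sigma=\chi$.

\smallskip
(iii) A sequence $\rho_e(t)$ either vanishes $\omega$-almost everywhere or defines an element of $\Gamma$. For a closed ideal $I\subset J_F$, let $D(I)$ be the set of $\alpha\in\Gamma$ such that $\alpha\le\rho_e(t)$ in $\Gamma$ for some positive $e\in I$ and some $t>0$. This is an initial segment, and by Lemma \ref{lem:growth} it has no largest element.

Conversely, let $D$ be an initial segment without a largest element, so that $1\notin D$. Put
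\[
I(D)=\{x\in F(A):\ \rho_{|x|}(t)\in D\cup\{0\}\text{ for all }t>0\}.
\]
This does not depend on the lifts. By the usual inequalities for singular values, it is a closed ideal, contained in $J_F$. Both maps preserve inclusions, and clearly $I\subset I(D(I))$ and $D(I(D))\subset D$.

Let $x\in I(D(I))$ be positive and let $t>0$. Then $(x-t)_+\lhd e$ for some positive $e\in I$. By Proposition \ref{prop:central}, $(x-t)_+\in I$. Hence $I=I(D(I))$.

Let $\alpha\in D$, and choose $\beta\in D$ strictly larger. Proposition \ref{prop:exist} gives a positive $e\in I(D)$ with $\rho_e(1/2)\ge\alpha$. Hence $D=D(I(D))$.

\smallskip
(iv) We use the formulation of (SI) from \cite{KR14}. Let $e\in J_F$ and $f\in F(A)$ be positive contractions with $\sup_k\|1-f^k\|_2<1$. We must find $s\in F(A)$ with $fs=s$ and $s^*s=e$. Since $\|1-f^k\|_2=1-\chi(f)^k$, we have $\chi(f)=1$. For $0<t<1$, the element $(f-1+t)_+$ lies outside $J_F$, so $e\lhd(f-1+t)_+$ as in (i). Proposition \ref{prop:central} gives $s\in F(A)$ with $s^*s=(e-t)_+$ and $\|fs-s\|\le t$. The $\ep$-test completes the proof.\qed

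\begin{rem}
The ideal $J_F$ has a description without traces: a positive $e\in F(A)$ lies in $J_F$ if and only if $a\mapsto ea$ is a nuclear map $A\to A_\omega$. One direction is Theorem \ref{thm:nuc}. For the other, compose with the weak limit map $A_\omega\to L(\F_n)$. This gives $\chi(e)$ times the inclusion $A\subset L(\F_n)$, which is not nuclear because $\F_n$ is not amenable.
\end{rem}

\section*{Appendix: A second proof of Theorem \ref{thm:dual} for free groups}

For $G=\F_n$ with $2\le n<\infty$, Proposition \ref{prop:small} gives a proof that does not use Theorem \ref{thm:HP}. Write $A^{**}=N\oplus P$, represent $P$ normally and faithfully on a Hilbert space $H$, and let $\pi\colon A\to P$ be the canonical map. As in Section 3, choose a net of positive contractions $c\in A$ with $\tau(c)\to0$ and $\pi(c)\to1$ strongly.

Let $y=\sum\lambda(g)\otimes y_g\in\C\F_n\odot P'$, and let $\xi\in H$ be a unit vector. By Proposition \ref{prop:small},
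\[
\Big|\sum_g\langle\pi(\lambda(g))y_g\xi,\xi\rangle\Big|=\lim_c\Big|\sum_g\langle\pi(c\lambda(g)c)y_g\xi,\xi\rangle\Big|\le\|y\|_{\min}.
\]
So the product map $A\odot P'\to\cL(H)$ is continuous for the minimal norm. Since $A$ is locally reflexive, the same holds for $P\odot P'\to\cL(H)$; see \cite[Section 9.2]{BO08}. Thus $P$ is semidiscrete, and hence injective.

\end{document}
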